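\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fc}{\mathfrak c}
\newcommand{\sr}{\mathsf r}
\newcommand{\ii}{\mathrm i}
\newcommand{\nT}[1]{\|#1\|_{\T}}
\DeclareMathOperator{\slog}{slog}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

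\begin{document}

\title[The arithmetic threshold for ac spectrum]{The Arithmetic Threshold for Absolutely Continuous Spectrum of Multifrequency Quasiperiodic Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $d$-frequency analytic quasiperiodic Schr\"odinger operator has absolutely continuous spectrum at small coupling for every frequency with $\beta(\alpha)<\infty$. More generally, this holds whenever the small divisors exceed a single exponential by an amount that is summable on the scale of the super-logarithm. For $d\geq2$ the summability is sharp: if it fails, there are a frequency obeying the same bound and an entire potential with no absolutely continuous spectrum at almost every coupling.
\end{abstract}

\maketitle

\section{Introduction and main results}

We study the operators on $\ell^2(\Z)$ given by
\[
(H_{\lambda v,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+\lambda v(\theta+n\alpha)u_n .
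\]
Here $v\in C^\omega(\T^d,\R)$ is the \emph{potential}, $\lambda\in\R$ the \emph{coupling} and $\theta\in\T^d=\R^d/\Z^d$ the \emph{phase}. The \emph{frequency} $\alpha$ is rationally independent: $\nT{k\cdot\alpha}>0$ for $k\in\Z^d\setminus\{0\}$, where $\nT{\cdot}$ is the distance to $\Z$. The absolutely continuous (ac) spectrum does not depend on $\theta$ \cite{LS} and is denoted by $\Sigma_{ac}(\lambda v,\alpha)$. At $\lambda=0$ it equals $[-2,2]$. We ask for which frequencies it survives at small $\lambda$.

For Diophantine $\alpha$ it survives by the theorem of Dinaburg and Sinai \cite{DiS}, and Eliasson \cite{E} showed that the spectrum is then purely ac. The underlying reducibility theory has been extended to conditions of Brjuno--R\"ussmann type \cite{CM,BCL}. For $d=1$ no arithmetic condition is needed, by work of Avila, Fayad and Krikorian \cite{AFK}, Hou and You \cite{HY}, and Avila \cite{Av}.

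\subsection{Multifrequency Schr\"odinger operators}

For $d\geq2$, the strongest results we know beyond the Brjuno condition are those of Hou, Wang and Zhou \cite{HWZ}. They obtained ac spectrum at small coupling for \emph{weak Liouvillean} $\alpha=(\tilde\alpha,\alpha')\in\T\times\T^{d-1}$. This means that the continued fraction denominators of $\tilde\alpha$ satisfy $\log\tilde q_{n+1}\leq\tilde q_n^{\,U}$ for some $U$, and that every divisor involving $\alpha'$ satisfies a Diophantine bound. They deduced that each finite value of
\[
\beta(\alpha)=\limsup_{|k|\to\infty}\frac1{|k|}\log\frac1{\nT{k\cdot\alpha}}
\]
is taken by \emph{some} frequency for which the ac spectrum survives. They also treated a family $\Omega(\chi)\subset\T^2$ with $\beta=\infty$.

We need no assumption on the direction of the resonances. Their size is measured with the \emph{super-logarithm}, the increasing bijection of $[0,\infty)$ defined by
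\[
\slog x=x\quad(0\leq x\leq1),\qquad \slog e^x=1+\slog x\quad(x\geq0).
\]
For a nonincreasing function $\kappa:[0,\infty)\to(0,1]$, let $\cD(\kappa)$ be the set of rationally independent $\alpha\in\T^d$ such that, for all but finitely many $k$,
\begin{equation}\label{class}
\slog\frac1{\nT{k\cdot\alpha}}\leq\slog|k|+1+\kappa(\slog|k|).
\end{equation}
With $0$ in place of $\kappa$ this would read $\nT{k\cdot\alpha}\geq e^{-|k|}$, and with $1$ it reads $\nT{k\cdot\alpha}\geq\exp(-e^{|k|})$.

\begin{Theorem}\label{main1}
Assume that $\int_0^\infty\kappa(s)\,ds<\infty$ and $\alpha\in\cD(\kappa)$. Then for every $v\in C^\omega(\T^d,\R)$ the Lebesgue measure of $\Sigma_{ac}(\lambda v,\alpha)$ tends to $4$ as $\lambda\to0$. In particular it is positive for all small $\lambda$.
\end{Theorem}

The choice $\kappa(s)=e^{-s}$ already gives the following, by Lemma \ref{slog} below.

\begin{Corollary}
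The conclusion of Theorem \ref{main1} holds for every $\alpha$ with $\beta(\alpha)<\infty$. More generally, it holds if there is $A$ such that $\nT{k\cdot\alpha}\geq\exp(-|k|^A)$ for all large $k$.
\end{Corollary}

The last condition is satisfied by all weak Liouvillean frequencies. The proof gives the same conclusion for a larger class of frequencies, which also contains $\Omega(\chi)$ and, for $d=1$, every irrational number (Remark \ref{contains}).

\subsection{Sharpness of the arithmetic condition}

Some condition is needed when $d\geq2$. As reported in \cite{HWZ}, Avila and Jitomirskaya \cite{AJ} found frequencies in $\T^2$ for which typical analytic potentials have no ac spectrum. Those frequencies have divisors that are at least doubly exponentially small. We show that the ac spectrum can disappear as soon as the hypothesis of Theorem \ref{main1} fails.

\begin{Theorem}\label{main2}
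Assume that $d\geq2$, $\kappa(s)\geq e^{-s}$ and $\int_0^\infty\kappa(s)\,ds=\infty$. Then there are $\alpha\in\cD(\kappa)$ and a real entire potential $v$ such that $\Sigma_{ac}(\lambda v,\alpha)=\varnothing$ for almost every $\lambda\in\R$.
\end{Theorem}

The normalization $\kappa\geq e^{-s}$ does not affect the convergence of the integral. Under it, the two theorems give a dichotomy for $d\geq2$: \emph{all frequencies of $\cD(\kappa)$ have ac spectrum for all analytic potentials at small coupling if and only if $\int\kappa<\infty$.} For instance, $\kappa(s)=(1+s)^{-a}$ has this property exactly when $a>1$. The dichotomy concerns the classes $\cD(\kappa)$. We do not classify individual frequencies, and we do not claim that the spectrum in Theorem \ref{main1} is purely ac.

Several tools come from earlier work. Non-resonant off-diagonal terms are eliminated as in \cite{HY}. Removing a large diagonal term on a narrower strip, and undoing this afterwards, is the device of \cite{KWYZ,HWZ}. Conjugating to rotations through an elliptic periodic approximant is an idea of \cite{AFK}. The passage from rotation numbers to energies refines an argument of \cite{ABD,HWZ}. The new ingredients are the choice of scales in Lemma \ref{scales} and the propagation of resonances in Section \ref{sec5}.

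\section{Preliminaries}

\subsection{Notation on functions}

We write $e(t)=e^{2\pi\ii t}$, $|k|=\sum|k_i|$ and $Tf=f(\cdot+\alpha)$. Let $|f|_h$ be the supremum of $|f|$ on the strip $|\Im\theta_i|<h$, let $|f|_0$ be the supremum on $\T^d$, and let
\[
\|f\|_h=\sum_k|\hat f(k)|e^{2\pi h|k|}\qquad(h\geq0).
\]
The last norm is submultiplicative. The truncation $\cT_N$ keeps the modes $|k|\leq N$. For $0<h\leq1$ we have
\[
|f|_h\leq\|f\|_h\leq Ch^{-d}|f|_{2h},\qquad |f-\cT_Nf|_{h/2}\leq e^{-\pi hN}\|f\|_h .
\]
The analytic extension of the complex conjugate of $f$ is denoted by $\bar f$. We put
\[
\Gamma(M)=\max_{0<|k|\leq M}\nT{k\cdot\alpha}^{-1}.
\]
By Dirichlet's theorem, $\Gamma(M)\geq M$.

\subsection{The super-logarithm}

For quantities tending to infinity, $x\ll y$ will always mean $\log x=o(\log y)$. Thus $y$ eventually exceeds every power of $x$.

\begin{Lemma}\label{slog}
Let $x\to\infty$ and $s=\slog x$. For fixed $A\geq1$ we have $\slog x^A-s=o(e^{-5s})$. If $\slog y-s\geq e^{-5s}$, then $x\ll y$.
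\end{Lemma}

\begin{proof}
We have $\slog't\leq1/t$ for $t\geq1$. Applying this between $\log\log x$ and $\log\log y$ gives
$\slog y-\slog x\leq\log(\log y/\log x)/\log\log x$ for $y\geq x$. Moreover $\log\log x=\slog^{-1}(s-2)$ grows faster than $e^{6s}$.
\end{proof}

\subsection{Cocycles, fibered rotation number}

We identify $SL(2,\R)$ with $SU(1,1)$ in the usual way, so that the rotation by the angle $2\pi\varphi$ is $R_\varphi=\operatorname{diag}(e(\varphi),e(-\varphi))$. The M\"obius action on the unit disc is written $A\cdot z$. A map $B$ \emph{conjugates} the cocycle $(\alpha,A)$ to $(\alpha,(TB)AB^{-1})$. Unless stated otherwise, cocycles and conjugacies take values in this group and are homotopic to a constant. The fibered rotation number $\rho(\alpha,A)$ \cite{H} is then invariant under conjugacy, and
\begin{equation}\label{rot}
\nT{\rho(\alpha,R_\varphi(I+F))-\hat\varphi(0)}\leq C|F|_0 .
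\end{equation}
The Schr\"odinger cocycle is $(\alpha,S_{E-v})$, where in real coordinates
\[
S_t=\begin{pmatrix}t&-1\\1&0\end{pmatrix},\qquad S_{E-v-w}=S_{E-v}(I+w\mathbf n),\qquad \mathbf n=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
Its iterates are denoted by $S^{(t)}_{E-v}$ and its Lyapunov exponent by $L(\alpha,E-v)$. Its rotation number $\rho(E)\in[0,\frac12]$ is continuous and nonincreasing in $E$.

\begin{Proposition}[\cite{K,S,DeS}]\label{kotani}
Let $Z=\{E\in\R:L(\alpha,E-v)=0\}$. Then $\Sigma_{ac}(v,\alpha)$ is the essential closure of $Z$. For almost every $E\in Z$, the derivative $\rho'(E)$ exists and is nonzero, and $(\alpha,S_{E-v})$ is conjugate to a cocycle of rotations by a measurable $B$ with $\int\|B\|^2<\infty$.
\end{Proposition}

If $B$ is a conjugacy, then $\cN=B\mathbf nB^{-1}$ is a nilpotent element of $su(1,1)$. Hence on the real torus
\begin{equation}\label{nil}
\cN_{22}\in\ii\R,\qquad \cN_{21}=\overline{\cN_{12}},\qquad |\cN_{12}|=|\cN_{22}|\geq C^{-1}|B|_0^{-2}.
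\end{equation}

\section{Proof of main results}

The KAM scheme uses the small divisors only along a sparse sequence of scales.

\begin{Definition}
A rationally independent $\alpha$ is \emph{admissible} if there is a sequence $M_n\to\infty$ such that
\begin{equation}\label{adm}
\Gamma(M_n)\ll M_{n+1},\qquad \Gamma(M_n)\ll\exp(M_n^{1/2}),\qquad \sum_n|\Theta_n|<\infty,
\end{equation}
where $\Theta_n\subset\T$ is the open $\exp(-M_n^{1/2})$-neighborhood of $\{k\cdot\alpha:|k|\leq M_{n+1}\}$.
\end{Definition}

\begin{Lemma}\label{scales}
If $\int\kappa<\infty$, then every $\alpha\in\cD(\kappa)$ is admissible.
\end{Lemma}

\begin{proof}
Put $\ell(k)=-\log\nT{k\cdot\alpha}$. We claim that for $H\geq2$ the set $\{\ell(k):0<|k|\leq H\}$ is covered by $d+1$ intervals of length $C\log H$. Otherwise there are $k_0,\dots,k_{d+1}$ with $\ell(k_{i+1})\geq\ell(k_i)+C\log H$. Lift them to $\mathbf k_i\in\Z^{d+1}$ of size $O(H)$ with $|\mathbf k_i\cdot(\alpha,1)|=\nT{k_i\cdot\alpha}$. By Cramer's rule there is a nontrivial integer relation $\sum a_i\mathbf k_i=0$ with $a_i=O(H^{d+1})$. If $C$ is large, the first nonzero term of $\sum a_i\mathbf k_i\cdot(\alpha,1)$ exceeds the sum of the others. This contradiction proves the claim.

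Call $X$ \emph{bad} if $\log\Gamma(X^3)>X^{1/2}$. Let $s$ be large, let $\slog H^{1/3}=s+\frac12$, and consider a bad $X$ with $\slog X\in[s,s+\frac12]$. There is $k$ with $|k|\leq X^3\leq H$ and $\ell(k)>X^{1/2}$. By \eqref{class} we have $\slog|k|\geq s-2$, and then by Lemma \ref{slog}
\[
\slog X-e^{-s}\leq\slog\ell(k)\leq\slog X+e^{-s}+\kappa(s-2).
\]
Since $X^{1/2}\geq C\log H$, the values $\ell(k)$ that occur here and lie in one of the $d+1$ intervals differ by a factor at most $2$. So the bad values of $\slog X$ in $[s,s+\frac12]$ have measure at most $(d+1)(\kappa(s-2)+3e^{-s})$.

It follows that the set of all bad values of $\slog X$ has finite measure. By the Borel--Cantelli lemma there is $t\in[0,1]$ such that $X_n=\slog^{-1}(t+n)$ is bad for only finitely many $n$. Put $M_n=X_n^3$. For large $n$ we have $\log\Gamma(M_n)\leq X_n^{1/2}$, $\log M_{n+1}=3X_n$ and $|\Theta_n|\leq C\exp(3dX_n-X_n^{3/2})$. This gives \eqref{adm}.
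\end{proof}

\begin{Remark}\label{contains}\rm
The frequencies $(\tilde\alpha,\alpha')\in\Omega(\chi)$ of \cite{HWZ} have denominators with $\tilde q_n^5<q_n'<4\tilde q_n^\chi$ and $\tilde q_{n+1}>e^{q_n'}$. Take $M_n=\tilde q_n^{1/2}$. Then $\Gamma(M_n)\leq2q_n'$ by \cite[Lemma 5.1]{HWZ}, and the points $k\cdot\alpha$ with $|k|\leq M_{n+1}$ lie within $1/M_{n+1}$ of $(\tilde q_nq_n')^{-1}\Z$. So these frequencies are admissible.

For $d=1$, given $M_n$, let $q$ be the first denominator of $\alpha$ above $\exp(M_n^{1/4})$ and put $M_{n+1}=q^{1/2}$. Then $\Gamma(M_{n+1})\leq2q$. Using the preceding convergent we get $|\Theta_n|\leq2q^{-1/2}+2\exp(M_n^{1/4}-M_n^{1/2})$. So every irrational number is admissible.
\end{Remark}

The main theorems follow from two dynamical statements, which are proved in Sections \ref{sec4} and \ref{sec5}.

\begin{Theorem}\label{red}
Let $\alpha$ be admissible and $h,\delta>0$. There are $\varepsilon>0$ and an open set $\Theta\subset\T$ with $|\Theta|<\delta$ such that the following holds. If $A=R_\varrho(I+F)$ with $\varrho\in\R$, $|F|_h<\varepsilon$ and $2\rho(\alpha,A)\notin\Theta$, then $(\alpha,A)$ is conjugate to a cocycle of rotations by a $C^\infty$ map $B$ with $|B-I|_0<\delta$.
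\end{Theorem}

Let $\xi_l$, $l\in\Z^2$, be independent and uniformly distributed on $[-1,1]$. Define the random entire potential
\[
v_\xi(\theta)=\sum_{l\in\Z^2}\xi_l\,e^{-|l|^2}\big(\cos2\pi l\cdot\theta+\sin2\pi l\cdot\theta\big).
\]

\begin{Theorem}\label{pos}
Let $d=2$, $\kappa(s)\geq e^{-s}$ and $\int\kappa=\infty$. There is $\alpha\in\cD(\kappa)$ such that $L(\alpha,E-\lambda v_\xi)>0$ for almost every $(E,\lambda,\xi)$.
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{main1}]
We use only that $\alpha$ is admissible. Fix a compact interval $J\subset(-2,2)$ and write $E=2\cos2\pi\rho_0(E)$. Choose $P_E$, smooth in $E\in J$, with $P_ES_EP_E^{-1}=R_{\rho_0(E)}$. Then
\[
A_E:=P_ES_{E-\lambda v}P_E^{-1}=R_{\rho_0(E)}(I+\lambda vP_E\mathbf nP_E^{-1}).
\]
Given a small $\delta>0$, let $|\lambda|<\delta$ be so small that Theorem \ref{red} applies to $A_E$ for all $E$ in $\mathcal E=\{E\in J:2\rho(E)\notin\Theta\}$. The Lyapunov exponent vanishes on $\mathcal E$.

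Let $E\in\mathcal E$, and let $B$ conjugate $A_E$ to $R_\varphi$. Put $\tau=\rho_0(E')-\rho_0(E)$. Since $A_{E'}=R_\tau A_E+O(\delta|E'-E|)$ and $|B-I|_0<\delta$, the same $B$ conjugates $A_{E'}$ to $R_{\varphi+\tau}(I+O(\delta|E'-E|))$. By \eqref{rot}, the Dini derivatives of $\rho$ at $E$ are at most $|\rho_0'(E)|+C\delta$ in modulus. Hence
\[
\int_{\mathcal E}|\rho_0'|+C\delta\geq|\rho(\mathcal E)|\geq|\rho(J)|-\delta\geq\int_J|\rho_0'|-C\delta .
\]
As $|\rho_0'|\geq1/(4\pi)$, we get $|J\setminus\mathcal E|\leq C\delta$. Proposition \ref{kotani} now gives $\liminf_{\lambda\to0}|\Sigma_{ac}|\geq4$. The opposite bound holds because the spectrum lies within $|\lambda||v|_0$ of $[-2,2]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
For $d=2$, combine Theorem \ref{pos}, Fubini's theorem and Proposition \ref{kotani}. For $d>2$, keep the potential and append to $\alpha$ a vector $\alpha''\in\T^{d-2}$ such that $\nT{k\cdot\alpha+l\cdot\alpha''}\geq C^{-1}(|k|+|l|)^{-d-1}$ whenever $l\neq0$. Almost every $\alpha''$ has this property, and then $(\alpha,\alpha'')\in\cD(\kappa)$.
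\end{proof}

\section{Proof of Theorem \ref{red}}\label{sec4}

Each KAM step first removes the off-diagonal part of the perturbation and then the diagonal part. We state both operations in the generality needed in Section \ref{sec5}.

\subsection{KAM step}

\begin{Lemma}\label{ric}
Let $0<h\leq1$ and $N,K\geq1$. Let $\varphi$ be real analytic with $|\Im\varphi|_h\leq1$. Let $T'$ be a Fourier multiplier of norm at most $1$ that agrees with $T$ on the modes $|k|\leq N$. Assume that $\cL=e(-2\varphi)T'-1$ has an inverse of norm at most $K$ for $\|\cdot\|_h$. There is an absolute constant $c_*>0$ such that the following holds for every complex matrix function $F$ with $\|F\|_h\leq c_*/K$.
\begin{enumerate}
\item The equation $\cL z=(I+F)\cdot z-z$ has a unique solution with $\|z\|_h\leq\frac12$, and $\|z\|_h\leq CK\|F\|_h$. Both $z$ and $u_F:=\log(1+F_{22}+F_{21}z)$ are holomorphic in $F$.
\item If $I+F$ is $SU(1,1)$-valued, there are a conjugacy $Y$ from $R_\varphi(I+F)$ to $R_{\varphi+g}(I+F_1)$, with $g$ real, and a function $\chi$ with $|\chi|_0\leq1$, such that
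\begin{gather*}
|Y-I|_h+|g|_h\leq CK\|F\|_h,\qquad |F_1|_{h/2}\leq Ce^{-\pi hN},\\
\big|g-\tfrac{\ii}{2\pi}(u_F+T\chi-\chi)\big|_0\leq Ce^{-\pi hN}.
\end{gather*}
\end{enumerate}
\end{Lemma}

\begin{proof}
The right-hand side of the equation is
\[
\frac{F_{12}+(F_{11}-F_{22})z-F_{21}z^2}{1+F_{22}+F_{21}z}.
\]
On the ball $\|z\|_h\leq\frac12$ its norm and its Lipschitz constant are $O(\|F\|_h)$. So (1) follows from the contraction principle. For (2), put
\[
Y=\frac1{\sqrt{1-z\bar z}}\begin{pmatrix}1&-z\\-\bar z&1\end{pmatrix},\qquad
\chi=\tfrac12\log(1-z\bar z),\qquad \zeta=\frac{T'z-Tz}{1-T\bar z\,T'z}.
\]
Since $T'z-Tz$ has only modes $|k|>N$, we have $|\zeta|_{h/2}\leq Ce^{-\pi hN}$. The equation for $z$ says that $R_\varphi(I+F)$ maps the vector $(z,1)$ to $e(-\varphi)e^{u_F}(T'z,1)$. Therefore the second column of $A'=(TY)R_\varphi(I+F)Y^{-1}$ is $e(-\varphi)e^u(\zeta,1)$, where
\[
u=u_F+\log(1-T\bar z\,T'z)-\chi-T\chi=u_F+T\chi-\chi+O(e^{-\pi hN}).
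\]
Because $A'\in SU(1,1)$, we have $u+\bar u=-\log(1-\zeta\bar\zeta)$. With $g=\ii(u-\bar u)/(4\pi)$ this gives
\[
A'=\frac1{\sqrt{1-\zeta\bar\zeta}}\begin{pmatrix}1&\zeta\\\bar\zeta&1\end{pmatrix}R_{\varphi+g},
\]
and all the estimates follow.
\end{proof}

When $\varphi$ is a constant $\rho$, we always take $T'=T\cT_N$. Then we may take $K$ to be any upper bound for $\max_{|k|\leq N}\nT{2\rho-k\cdot\alpha}^{-1}$.

\begin{Lemma}\label{gauge}
Let $A=R_\varphi(I+F)$ with $|\varphi-\hat\varphi(0)|_h\leq D$, and let $0<4h'\leq h\leq1$. Assume that
\[
\tau=h'h^{-d-1}\Gamma(N)D\leq1,\qquad \varepsilon'=|F|_h+h^{-d}De^{-\pi hN}\leq1 .
\]
Let $\psi$ be the zero-mean solution of $T\psi-\psi=\cT_N\varphi-\hat\varphi(0)$. Then $|\Im\psi|_{h'}\leq C\tau$, and $R_{-\psi}$ conjugates $A$ to $R_\rho(I+F')$ with $\rho=\rho(\alpha,A)$ and $|F'|_{h'}\leq C\varepsilon'$.
\end{Lemma}

\begin{proof}
The function $\psi$ is real on $\T^d$, and $|\nabla\psi|_{h/4}\leq Ch^{-d-1}\Gamma(N)D$. This bounds $\Im\psi$, and hence $R_{\pm\psi}$, on the strip of width $h'$. The conjugated cocycle is $R_{\hat\varphi(0)+\varphi-\cT_N\varphi}(I+R_{-\psi}FR_\psi)$. Finally, \eqref{rot} allows us to replace $\hat\varphi(0)$ by $\rho$.
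\end{proof}

\subsection{Proof of Theorem \ref{red}}

Let $n$ be large, and put
\[
\Theta=\bigcup_{j\geq n}\Theta_j,\qquad h_j=\Gamma(M_j)^{-2},\qquad \varepsilon_j=\exp(-M_j^{2/3}).
\]
Write $\rho=\rho(\alpha,A)$. If $\varepsilon$ is small, then by \eqref{rot} we have $A=R_\rho(I+F_n)$ with $|F_n|_{h_n}\leq\varepsilon_n$. Put $B_n=I$.

Suppose that $B_j$ conjugates $A$ to $R_\rho(I+F_j)$ with $|F_j|_{h_j}\leq\varepsilon_j$. Since $2\rho\notin\Theta_j$, Lemma \ref{ric} applies with width $h_j/2$, $N=M_{j+1}$ and $K=\exp(M_j^{1/2})$. By \eqref{adm} it gives a conjugacy $Y_j$ with $|Y_j-I|_{h_j/2}\leq\varepsilon_j^{1/2}$.

Next apply Lemma \ref{gauge} with $h=h_j/4$, $h'=h_{j+1}$, $D=1$ and the same $N$. Since $1/h_j\ll M_{j+1}\leq\Gamma(M_{j+1})$, we obtain $\psi_j$ with $|\Im\psi_j|_{h_{j+1}}\leq M_{j+1}^{-1/2}$. The map $B_{j+1}=R_{-\psi_j}Y_jB_j$ conjugates $A$ to $R_\rho(I+F_{j+1})$, where
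\[
|F_{j+1}|_{h_{j+1}}\leq Ch_j^{-d}\exp(-h_jM_{j+1}/2)\leq\varepsilon_{j+1}.
\]
This completes the induction.

Put $\Psi_j=\sum_{n\leq i<j}\psi_i$ and $\tilde B_j=R_{\Psi_j}B_j$. Then $|\Im\Psi_j|_{h_j}\leq1$ and $\tilde B_{j+1}=R_{\Psi_j}Y_jR_{-\Psi_j}\tilde B_j$. Hence $|\tilde B_{j+1}-\tilde B_j|_{h_j/2}\leq C\varepsilon_j^{1/2}$. By \eqref{adm}, the series $\sum h_j^{-m}\varepsilon_j^{1/2}$ converges for every $m$. So $\tilde B_j$ converges in $C^\infty$ to some $B$, and $|B-I|_0<\delta$ if $n$ is large. Since $\tilde B_j$ conjugates $A$ to within $C\varepsilon_j$ of a cocycle of rotations, $B$ conjugates $A$ to a cocycle of rotations. \qed

\section{Proof of Theorem \ref{pos}}\label{sec5}

We first describe the plan. The frequency has a sequence of resonances $k_n$, and the variable $x=k_n\cdot\theta$ moves with speed about $1/X_n$. When $x$ is frozen, the rotation number depends on $x$, with some oscillation $\delta_n$. If $1/\delta_n\ll\log X_n$, orbits stay for a long time in a spectral gap of the frozen system, and the transfer matrices grow. If $\log X_n\ll1/\delta_n$, the gaps are crossed too fast for that. The crossing then creates high harmonics, which give a lower bound for $\delta_{n+1}$. In this way $\slog(1/\delta_n)$ increases by essentially at most $1$ at each level, whereas $\slog X_n$ may increase by $1+\kappa$. As $\int\kappa=\infty$, the first alternative must occur.

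\subsection{Construction of the frequency}

Let $\nu$ be the probability measure on triples $(E,\lambda,\xi)$ for which $E$ and $\lambda$ are standard Gaussians independent of $\xi$ and of each other. We construct \emph{levels} $n=0,1,\dots$, each of which is either \emph{periodic} or \emph{slow}. Level $0$ is periodic, with $U_0=I$, $p_0=1$, $Q_0=2$ and $X_0=\slog^{-1}c_0$, where $c_0$ is very large. Given level $n-1$, put
\[
\mu_n=e^{-3c_{n-1}},\qquad\kappa_n=\kappa(c_{n-1}+2),
\]
and make the following three choices.

\emph{The resonance.} Let $s_{n-1}=\lceil X_{n-1}^{1/10}\rceil$, $j_{n-1}=1+Q_{n-1}s_{n-1}$ and
\[
U_n=\begin{pmatrix}j_{n-1}&Q_{n-1}\\s_{n-1}&1\end{pmatrix}U_{n-1}\in SL(2,\Z).
\]
Let $k_n$ be the first row of $U_n$.

\emph{The rational point.} Put $b_n=c_{n-1}+1+\mu_n$ if level $n-1$ is periodic, and $b_n=b_{n-1}+1+\mu_n$ if it is slow. Let $Q_n$ be a prime between $\slog^{-1}b_n$ and twice that number. Choose
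\begin{equation}\label{star}
\omega^*_n\in\frac{p_{n-1}}{Q_{n-1}}-\frac{[1.4,\,1.6]}{Q_{n-1}X_{n-1}}\quad\text{with}\quad\nT{l\omega_n^*}\geq X_{n-1}^{-3}l^{-2}\quad(l\geq1).
\end{equation}
This is possible because the last condition excludes measure at most $4X_{n-1}^{-3}$. Let $p_n$ be an integer nearest to $Q_n\omega_n^*$, and put $r_n=U_n^{-1}(0,p_n/Q_n)\in\T^2$.

Lift the action of $S_t$ on the unit circle $\R/\Z$ to homeomorphisms $\tilde S_t$ of $\R$ that are continuous in $t$. For a continuous potential $v$ define
\begin{gather*}
\Phi_n(\theta)=Q_n^{-1}\,\tilde S_{E-v(\theta+(Q_n-1)r_n)}\circ\dots\circ\tilde S_{E-v(\theta)}(0),\\
\delta_n(E,v)=\osc\Phi_n=\max\Phi_n-\min\Phi_n .
\end{gather*}

\emph{The speed.} Consider the candidates $c=c_{n-1}+1+\kappa_n/4+10i\mu_n$, for integers $0\leq i\leq\lceil e^{c_{n-1}}\rceil$. They are at most $c_{n-1}+1+\kappa_n/2$, because $\kappa(s)\geq e^{-s}$. At most one of them has $|c-1-b_n|<5\mu_n$, and we discard it. The sets
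\[
\big\{(E,\lambda,\xi):\slog(1/\delta_n(E,\lambda v_\xi))\in[c-1-\mu_n,\,c-1+4\mu_n]\big\}
\]
are pairwise disjoint. So we can choose a candidate $c=c_n$ whose set $\mathcal B_n$ satisfies $\nu(\mathcal B_n)\leq e^{-c_{n-1}}$. Level $n$ is periodic if $c_n-1>b_n$, and slow otherwise. Define $X_n$, $N_n$ and $H_n^\pm$ by
\begin{gather*}
\slog X_n=c_n,\qquad\slog N_n=c_{n-1}+2\mu_n,\\
\slog H_n^-=c_n-1-\mu_n,\qquad\slog H_n^+=c_n-1+3\mu_n .
\end{gather*}

By induction, $c_{n-1}+3\mu_n\leq b_n\leq c_{n-1}+1+\mu_n$. Comparing super-logarithms by Lemma \ref{slog}, we obtain at all levels
\begin{equation}\label{all}
X_{n-1}\ll N_n\ll Q_n\ll X_n,\qquad\log Q_n\ll N_n,\qquad\log N_n\ll X_{n-1}.
\end{equation}
At periodic levels we also have
\begin{equation}\label{per}
Q_n\ll\log X_n,\qquad X_n\ll\log Q_{n+1},
\end{equation}
and at slow levels
\begin{equation}\label{slow}
N_n\ll H_n^-\ll\log X_n\ll H_n^+\ll Q_n\ll\log Q_{n+1},\qquad\log N_{n+1}\ll H_n^+ .
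\end{equation}
These relations are uniform as $c_{n-1}\to\infty$. We take $c_0$ so large that the inequalities used in this subsection hold at every level. In particular $\|U_n^{\pm1}\|\leq X_{n-1}^{1/8}$. Also $Q_n\nmid p_n$ by \eqref{star}, so $r_n$ has order exactly $Q_n$.

\emph{There are infinitely many periodic levels.} Indeed $c_n\leq c_0+2n$ and $\kappa$ is monotone, so $\sum\kappa_n=\infty$ and $c_n-n\to\infty$. If all large levels were slow, then $b_n-n$ would be bounded, contradicting $c_n-1<b_n$. This is the only use of $\int\kappa=\infty$.

\begin{Lemma}\label{freq}
There is $\alpha\in\cD(\kappa)$ such that, with $(\eta_n,\omega_n)=U_n\alpha$ modulo $\Z^2$, the following hold for all $n\geq1$.
\begin{enumerate}
\item $1\leq X_n\eta_n\leq2$, $|\omega_n-p_n/Q_n|\leq X_n^{-4/5}$ and $|\alpha-r_n|\leq X_n^{-3/4}$.
\item $\nT{l_1\eta_n+l_2\omega_n}\geq X_{n-1}^{-4}|l|^{-2}$ if $l_2\neq0$ and $|l|\leq Q_n^{1/4}$.
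\item $\Gamma(X_n^{1/20})\leq2X_n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\Omega_n$ be the nonempty compact set of $\alpha$ with $\nT{\eta_n}\leq2/X_n$ and $\nT{\omega_n-p_n/Q_n}\leq X_n^{-4/5}$. Modulo $1$ we have
\[
\eta_n=\eta_{n+1}-Q_n\omega_{n+1},\qquad\omega_n=\omega_{n+1}-s_n\eta_n .
\]
If $\alpha\in\Omega_{n+1}$, then $\omega_{n+1}=p_n/Q_n-t/(Q_nX_n)$ with $t\in[1.3,1.7]$. This gives (1) at level $n$, and $\alpha\in\Omega_n$. Take $\alpha\in\bigcap\Omega_n$. Part (2) follows from \eqref{star}, since $|\eta_n|+|\omega_n-\omega_n^*|\leq1/Q_n$.

For (3), write $k=(l_1,l_2)U_n$ for $0<|k|\leq X_n^{1/20}$. Then $|l|\leq X_n^{1/15}$. If $Q_n\nmid l_2$, then $\nT{k\cdot\alpha}\geq1/(2Q_n)$ by (1). If $l_2=uQ_n$, then
\[
k\cdot\alpha=(l_1-uj_n)\eta_n+u\eta_{n+1}\pmod 1 .
\]
Here $0<|l_1-uj_n|\leq X_n^{1/4}$, because $|l_1|<j_n$. Hence $\nT{k\cdot\alpha}\geq1/(2X_n)$.

Finally let $X_{n-1}^{1/20}<|k|\leq X_n^{1/20}$. Then $c_{n-1}-\mu_n\leq\slog|k|\leq c_{n-1}+2$. By (3), $\slog\nT{k\cdot\alpha}^{-1}\leq c_n+\mu_n$. Since $c_n+2\mu_n\leq c_{n-1}+1+\kappa_n$, we obtain \eqref{class}.
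\end{proof}

\subsection{Good potentials}

Until the last subsection we fix $E$, $\lambda\neq0$ and $\gamma>0$, and $v$ denotes the random potential $\lambda v_\xi$. The level $n$ is always large. Constants may depend on $E,\lambda,\gamma$, but not on $n$ or $\xi$. A potential $v$, with $\rho=\rho(\alpha,S_{E-v})$, is \emph{good} if
\begin{gather}
\sup_{t\geq1}\int_{\T^2}\|S^{(t)}_{E-v}\|\,d\theta\leq1/\gamma,\label{G1}\\
\nT{4\rho-k\cdot\alpha}\geq\gamma(1+|k|)^{-3}\qquad(k\in\Z^2).\label{G2}
\end{gather}
In particular $\nT{2\rho-k\cdot\alpha}\geq N^{-4}$ for $|k|\leq N$ and large $N$. A statement about level $n$ holds \emph{eventually} if for almost every good $v$ it is true for all large $n$. By the Borel--Cantelli lemma, it suffices that the exceptional sets have summable outer probabilities.

We say that $v$ is \emph{reduced at level $n$} if some $B$ conjugates $S_{E-v}$ to $R_\rho(I+F)$, with
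\[
|B|_h\leq1/h,\qquad|F|_h\leq N_n^{-100},\qquad h=X_{n-1}^{-2}.
\]
A function is \emph{tame} at level $n$ if it is analytic and bounded by $X_{n-1}^C$ on a strip of width $X_{n-1}^{-C}$. Tameness is preserved by the change of coordinates $(x,y)=U_n\theta$.

Suppose that a tame $B$ conjugates $(\alpha,S_{E-v})$ to $(\alpha,R_\varphi(I+F))$ with $|F|_0\leq1/Q_n$. Replacing $\alpha$ by $r_n$ changes $F$ by at most $X_n^{-1/2}$. A lift of the action of $B$ on the circle differs from a fixed translation by at most $X_{n-1}^C$. Therefore
\begin{equation}\label{birk}
\Phi_n(\theta)=\frac1{Q_n}\sum_{0\leq i<Q_n}\varphi(\theta+ir_n)+\text{const}+O(Q_n^{-1/2}).
\end{equation}

The next lemma is our only source of probability estimates. Let $W_H$ be the space of real trigonometric polynomials of degree at most $H$, with the norm $\|\cdot\|_0$.

\begin{Lemma}\label{sub}
Let $H$ be large, $\sr=e^{-H}$ and $\epsilon>0$. Let $\cS$ be a Borel set of potentials and $\mathcal V\subset\cS$. Assume that for each $v\in\mathcal V$ there are a real function $f$ on the ball of radius $\sr$ in $W_H$, with $C^3$ norm at most $1/\sr$, and $u\in W_H$ with $\|u\|_0\leq1$, such that:
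\begin{enumerate}
\item $f(0)\geq-\epsilon$, and $f(w)\leq\epsilon$ whenever $v+w\in\cS$;
\item $|\partial_uf(0)|\geq\sr$ or $\partial_u^2f(0)\geq\sr$.
\end{enumerate}
Then $\mathcal V$ has outer probability at most $\sqrt\epsilon\exp(H^5)$.
\end{Lemma}

\begin{proof}
Take a symmetric $\sr^2/10$-net in the unit ball of $W_H$, of cardinality at most $\exp(CH^3)$. We may replace $u$ by a point of the net, so that (2) holds with $\sr/2$, and choose its sign so that $\partial_uf(0)\geq0$. Taylor's formula then gives $f(su)\geq-\epsilon+\sr s^2/8$ for $0\leq s\leq\sr^2/2$. By (1), $v$ belongs to the Borel set
\[
\mathcal V_u=\big\{v\in\cS:\ |\{s\in[0,\sr^2/2]:v+su\in\cS\}|\leq4\sqrt{\epsilon/\sr}\big\}.
\]
On a line parallel to $u$, each parameter interval of length $\sr^2/2$ meets $\mathcal V_u$ in measure at most $4\sqrt{\epsilon/\sr}$. Condition on the $\xi_l$ with $|l|>H$. The remaining part of $v$ is uniformly distributed in a box in $W_H$ of bounded Euclidean diameter and of volume at least $\exp(-CH^4)$. By Fubini's theorem, $\mathcal V_u$ has probability at most $\sqrt\epsilon\exp(CH^4)$. Now sum over the net.
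\end{proof}

\begin{Lemma}\label{grow}
Let $\epsilon$ be small and $t=\lfloor1/\epsilon\rfloor$. Let $M$ be a real $2\times2$ matrix with $\|M\|\leq1/\epsilon$, $|\det M-1|\leq\epsilon^8$ and $(\tr M)^2-4\det M\geq\epsilon$. If $\|M_i-M\|\leq\epsilon^8$ for $1\leq i\leq t$, then $\|M_t\cdots M_1\|\geq\exp(\epsilon^{-1/3})$.
\end{Lemma}

\begin{proof}
The moduli of the eigenvalues of $M$ differ by at least $\sqrt\epsilon$, and $M$ is diagonalized by a matrix with condition number $O(\epsilon^{-3})$. In that basis, with the expanding direction first, each $M_i$ preserves the cone $|x_2|\leq|x_1|$. On this cone it multiplies $|x_1|$ by at least $1+\sqrt\epsilon/4$.
\end{proof}

\subsection{Periodic levels}

The following proposition assumes nothing about earlier levels.

\begin{Proposition}\label{Pper}
Eventually, if level $n$ is periodic, then $\delta_n\leq1/Q_n$ and $v$ is reduced at level $n+1$.
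\end{Proposition}

\begin{proof}
We drop the index $n$ and put $\epsilon=\exp(-\sqrt{\log X})$. By \eqref{per}, $Q\ll\log(1/\epsilon)$, and clearly $1/\epsilon\ll X$. Let $M(\theta)$ be the $Q$-th iterate of $S_{E-v}$ over the translation by $r$. Then $|M|_1\leq C^Q\leq1/\epsilon$.

\emph{Step 1: good potentials satisfy $|\tr M|_0\leq2+\epsilon$.} Suppose that $|\tr M(\theta_0)|>2+\epsilon$. For $|\theta-\theta_0|\leq\epsilon^{10}$ and $i\leq1/\epsilon$, the matrices $S^{(Q)}_{E-v}(\theta+iQ\alpha)$ are within $\epsilon^8$ of $M(\theta_0)$. Lemma \ref{grow} then contradicts \eqref{G1}.

\emph{Step 2: eventually $|\tr M|_0\leq2-\epsilon$.} Let $\cS$ be the set of potentials with $|\tr M|_0\leq2+\epsilon$. Let $v\in\cS$, and suppose that $G=\pm M(\theta_0)$ has trace at least $2-\epsilon$. Define $f(w)=\pm\tr M(\theta_0)-2$, computed for the potential $v+w$. Its $C^3$ norm on the unit ball is at most $C^Q$.

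Using Fej\'er kernels in the variable $y$, we can choose $w\in W_{Q^2}$ with $\|w\|_0\leq|t_1|+|t_2|$ that takes the values $t_1,0,\dots,0,t_2$ at the points $\theta_0+ir$, $0\leq i<Q$. In real coordinates we then have
\[
f(w)=f(0)+t_1G_{12}-t_2G_{21}-t_1t_2G_{22}.
\]
If $|G_{12}|$ or $|G_{21}|$ is at least $\frac14$, so is a first derivative of $f$. Otherwise $G_{11}G_{22}\geq\frac{15}{16}$, so $G_{22}\geq\frac13$, and the second derivative in the direction $(1,-1)$ is at least $\frac23$. By Lemma \ref{sub} with $H=Q^2$, such $v$ have outer probability at most $1/Q$.

\emph{Step 3: consequences.} Assume that $|\tr M|_0\leq2-\epsilon$. Then $M(\theta)$ fixes no line, so $Q\Phi_n$ omits $\frac12\Z$. Hence $\delta_n\leq1/Q$.

Let $(a,b)$ be the first row of $M$ in $SU(1,1)$. The fixed point of $M$ in the disc is
\[
z_0=\frac{\ii b}{\Im a\pm\sqrt{1-(\Re a)^2}},
\]
where the sign is that of $\Im a$ and is constant on $\T^2$. We have $1-|z_0|^2\geq\epsilon^2$, and by uniqueness $S_{E-v}(\theta)\cdot z_0(\theta)=z_0(\theta+r)$. Form the matrix $Y$ of the proof of Lemma \ref{ric} with $z_0$ in place of $z$. It conjugates $(r,S_{E-v})$ to $(r,R_\varphi)$ for some real $\varphi$. Both $Y$ and $\varphi$ are bounded by $\epsilon^{-C}$ on a strip of width $\epsilon^C$, on which we may also assume $|\Im\varphi|\leq1/Q$. Over $\alpha$, the same $Y$ gives $R_\varphi(I+F)$ with $|F|_{\epsilon^C}\leq\epsilon^{-C}X^{-3/4}$.

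Let $T_r$ be the translation by $r$ and put $\varphi_Q=\sum_{i<Q}T_r^i\varphi$. Then $2\cos2\pi\varphi_Q=\tr M$, so $|e(-2\varphi_Q)-1|\geq\sqrt\epsilon$ on $\T^2$. The identity
\[
(e(-2\varphi)T_r-1)^{-1}=(e(-2\varphi_Q)-1)^{-1}\sum_{0\leq i<Q}(e(-2\varphi)T_r)^i
\]
bounds this inverse by $\epsilon^{-C}$ for the norm $\|\cdot\|_h$, with a suitable $h=\epsilon^C$. Put $N=X^{1/20}$ and $T'=T\cT_N+T_r(1-\cT_N)$. Since $\|T'-T_r\|\leq X^{-1/2}$, Lemma \ref{ric} applies with $K=\epsilon^{-C}$. Then apply Lemma \ref{gauge} with $h'=X^{-2}$, using Lemma \ref{freq}(3). The result is $R_\rho(I+F')$ with $|F'|_{h'}\leq\exp(-X^{1/30})\leq N_{n+1}^{-100}$, and the total conjugacy is bounded by $\epsilon^{-C}\leq X^2$.
\end{proof}

\subsection{Lower bounds for the oscillation}

For a good potential, the operator $\cL_0=e(-2\rho)T-1$ is invertible on $C^\infty(\T^2)$ by \eqref{G2}. Given a conjugacy $B$, put $\cN=B\mathbf nB^{-1}$. For $k=k_n$ or $k=-k_n$, define
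\begin{align*}
\cM_1(w)&=\int w\,\cN_{22}\,e(-k\cdot\theta)\,d\theta,\\
\cM_2(w,w')&=\int\big[w'\cN_{21}\cL_0^{-1}(w\cN_{12})+w\cN_{21}\cL_0^{-1}(w'\cN_{12})-ww'\cN_{22}^2\big]e(-k\cdot\theta)\,d\theta .
\end{align*}

\begin{Lemma}\label{resp}
Let $H\leq X_{n-1}$ and $\log N_n\ll H\ll\log Q_n$. Consider the good $v$ that are reduced at level $n$ by some $B$ for which, with one of the two signs of $k$, $\cM_1$ or $\cM_2$ has norm at least $1/N_n$ on $W_H\otimes\C$. Among them, those with $\delta_n<Q_n^{-1/10}$ have outer probability at most $1/H$.
\end{Lemma}

\begin{proof}
Write $N=N_n$. The map $B$ conjugates $S_{E-v-w}$ to $R_\rho(I+F_w)$, where $I+F_w=(I+F)(I+w\cN)$. For $w\in W_H\otimes\C$ with $\|w\|_0<N^{-5}$, Lemma \ref{ric} applies with $h=X_{n-1}^{-2}/2$ and $K=N^4$. Let $\cM(w)$ be the $k$-th Fourier coefficient of $u_{F_w}$. It is holomorphic in $w$ and bounded by $1$.

Let $w$ be real. We have $k\cdot r_n\in\Z$, $\nT{k\cdot\alpha}\leq2/X_n$ and $e^{-\pi hN}\leq Q_n^{-2}$. So Lemma \ref{ric}(2) and \eqref{birk} give
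\begin{equation}\label{Mdelta}
|\cM(w)|\leq2\pi\delta_n(E,v+w)+Q_n^{-1/3}.
\end{equation}

The map $F\mapsto u_F$ is holomorphic and bounded on a ball of radius $c_*/K$. By Cauchy's estimates, replacing $F$ by $0$ in $F_w$ changes $D\cM(0)$ and $D^2\cM(0)$ by $O(N^{-50})$. For $F=0$ we have $z=\cL^{-1}(w\cN_{12})+O(w^2)$, and hence
\[
u_{F_w}=w\cN_{22}-\tfrac12w^2\cN_{22}^2+w\cN_{21}\cL^{-1}(w\cN_{12})+O(w^3).
\]
The operators $\cL$ and $\cL_0$ differ only on modes above $N$, where $w\cN_{12}$ is exponentially small. Therefore $D^i\cM(0)=\cM_i+O(N^{-50})$ for $i=1,2$.

By polarization, the first or second derivative of $\cM$ in some real unit direction has modulus at least $N^{-2}$. Take $f=\Re(\sigma\cM)$, where $|\sigma|=1$ is chosen to make that derivative positive. By \eqref{Mdelta}, Lemma \ref{sub} applies with $\cS=\{\delta_n<Q_n^{-1/10}\}$ and $\epsilon=8Q_n^{-1/10}$.
\end{proof}

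\begin{Proposition}\label{Pstart}
Eventually, if level $n$ is periodic, then $\delta_{n+1}\geq Q_{n+1}^{-1/10}$.
\end{Proposition}

\begin{proof}
By Proposition \ref{Pper} we may assume that $v$ is reduced at level $n+1$. For $w=e(k_{n+1}\cdot\theta)$, \eqref{nil} gives $|\cM_1(w)|=|\int\cN_{22}|\geq C^{-1}X_n^{-4}\geq1/N_{n+1}$. Apply Lemma \ref{resp} at level $n+1$ with $H=X_n$.
\end{proof}

\subsection{Slow levels}

In this subsection level $n$ is slow. We use the coordinates $(x,y)=U_n\theta$, in which $\alpha=(\eta,\omega)$ and $k_{n+1}=(j,Q)$, and we drop the index $n$ from $\eta,\omega,j,Q,X$. Note that $X^{1/10}\leq j\leq X^{1/9}$.

\begin{Lemma}\label{nf}
Let $N=N_n$ or $N=H_n^+$, and let $v$ be good. Assume that a tame map conjugates $S_{E-v}$ to $R_\rho(I+F_0)$, where $N^{100}F_0$ is tame. Then a tame $B$ conjugates $S_{E-v}$ to $R_{\varphi(x)}(I+F)$, where $\varphi$ is a real trigonometric polynomial in $x$ of degree at most $N$ and mean $\rho$. For some $h=X_{n-1}^{-C}$,
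\[
|\varphi-\rho|_h\leq N^{-90},\qquad|F|_h\leq\exp(-N^{0.9}),\qquad\osc\varphi=\delta_n+O(Q^{-1/2}).
\]
\end{Lemma}

\begin{proof}
Lemma \ref{ric} with $K=N^4$ gives $R_{\rho+g}(I+F_1)$, where $N^{96}g$ and $\exp(N^{0.95})F_1$ are tame. In the coordinates $(x,y)$, absorb the modes $|l|>N$ of $g$ into the remainder. By Lemma \ref{freq}(2), the modes with $l_2\neq0$ and $|l|\leq N$ form a coboundary $T\psi-\psi$ with $N^{94}\psi$ tame. Conjugating by $R_{-\psi}$ removes them. By \eqref{rot}, the mean of $g$ can also be absorbed into the remainder. The last estimate follows from \eqref{birk}, since $\log Q\ll N$ and the translation by $r_n$ fixes $x$.
\end{proof}

We first show that a large oscillation is incompatible with \eqref{G1}.

\begin{Proposition}\label{Pkill}
Eventually, if level $n$ is slow and $v$ is reduced at level $n$, then $\delta_n<1/H_n^-$.
\end{Proposition}

\begin{proof}
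Put $H=H_n^-$, $K=H^{81}$ and $\epsilon=\exp(-H^{31})$. Assume that $\delta_n\geq1/H$. Let $B$ and $\varphi$ be given by Lemma \ref{nf} with $N=N_n$, and put $\cN=B\mathbf nB^{-1}$. The range of $2\varphi$ has length at least $1/H$.

\emph{Step 1: a resonance.} By Dirichlet's theorem and Lemma \ref{freq}(2), there is $q\leq10H$ with $H^{-3}\leq\nT{q\omega}\leq1/(10H)$. So for some multiple $m\in[H^5,2H^5]$ of $q$, the point $m\omega$ lies modulo $1$ in the middle third of the range of $2\varphi$. Choose an interval $J$ on which a lift $t(x)$ of $2\varphi(x)-m\omega$ stays in $[-K^{-2},K^{-2}]$ and takes both extreme values.

For fixed $x\in J$, conjugate the one-frequency cocycle $(\omega,S_{E-v-w}(x,\cdot))$ by $R_{-my/2}B(x,y)$. Up to sign, the result is the $1$-periodic map
\[
G=R_{t(x)/2}\,R_{-my/2}(I+F_1)(I+w\cN)R_{my/2}.
\]
Here $F_1$ accounts for $F$ and for the replacement of $B(x+\eta,\cdot)$ by $B(x,\cdot)$. We use the norm $\|\cdot\|=\|\cdot\|_{H^{-7}}$ in the variable $y$. Then $\|F_1\|\leq K^{-4}$, and $\|G-I\|\leq CK^{-2}$ for all $w\in W_{H^6}\otimes\C$ with $\|w\|_0\leq K^{-3}$.

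\emph{Step 2: averaging.} Let $T_\omega$ be the translation by $\omega$, and put $T'=T_\omega\cT_{H^{40}}$. By Lemma \ref{freq}(2), $T'-1$ has an inverse of norm at most $K$ on functions of zero mean. Write $[\,\cdot\,]$ for the mean in $y$. For any matrix function $G$ with $\|G-I\|\leq c/K$, where $c$ is a small constant, the system
\[
T'Y-Y=(G-I)(I+Y)-(I+T'Y)(M-I),\qquad M=[G(I+Y)]
\]
has a unique small solution $Y$ of zero mean, by the contraction principle. The solution is holomorphic in $G$ and preserves the real structure. It satisfies $\|Y\|\leq CK\|G-I\|$ and
\begin{equation}\label{avg}
M=[G]+O(K\|G-I\|^2).
\end{equation}
The system says that $G(I+Y)=(I+T'Y)M$. Hence, for real $y$,
\begin{equation}\label{avg2}
(I+T_\omega Y)^{-1}G(I+Y)=M+O(\epsilon^{10}).
\end{equation}
Averaging the logarithm of the determinant gives $\det M=1+O(\epsilon^{10})$.

For $w=0$, \eqref{avg} gives $\Im M_{11}=\sin\pi t(x)+O(K^{-3})$. So $\Im M_{11}=0$ at some $x_0\in J$. Fix $x=x_0$, and for real $w$ put
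\[
f(w)=|M_{12}|^2-(\Im M_{11})^2=\tfrac14\big((\tr M)^2-4\det M\big).
\]
Then $f(0)\geq0$. The $C^3$ norm of $f$ on the ball of radius $K^{-4}$ is at most $K^C$.

\emph{Step 3: $f(w)\leq\epsilon$ if $v+w$ satisfies \eqref{G1}.} Let $|x-x_0|\leq\epsilon^{10}$ and $i\leq1/\epsilon$. Since $1/\epsilon\ll X$, the matrix $S_{E-v-w}(x+i\eta,y+i\omega)$ is within $\epsilon^9$ of $S_{E-v-w}(x_0,y+i\omega)$. By \eqref{avg2}, after a conjugacy of size at most $H$, these matrices are within $\epsilon^8$ of $\pm M$. If $f(w)>\epsilon$, then Lemma \ref{grow} contradicts \eqref{G1}.

\emph{Step 4: opening the gap.} The function $\fc=\cN_{12}(x_0,\cdot)$ is tame. By \eqref{nil} there is $l$ with $|l|\leq X_{n-1}^C$ and $|\hat\fc(l)|\geq X_{n-1}^{-C}$. Take $u=\cos2\pi(m-l)y$, which lies in $W_{H^6}$. Since $m\geq H^5$, the Fourier coefficients of $\cN(x_0,\cdot)$ of order at least $m/2$ are $O(e^{-H})$. From \eqref{avg} and Cauchy's estimates we get, at $w=0$,
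\begin{gather*}
\partial_uM_{12}=\tfrac12\hat\fc(l)+O(H/K),\qquad\partial_uM_{11}=O(H/K),\\
M_{12}=O(K^{-2}),\qquad\partial_u^2M=O(HK).
\end{gather*}
Since $\Im M_{11}=0$ at $w=0$, it follows that $\partial_u^2f(0)=\frac12|\hat\fc(l)|^2+O(H/K)\geq1/H$.

Apply Lemma \ref{sub} with $H^6$ in place of $H$ and with $\cS$ defined by \eqref{G1}. The potentials under consideration have outer probability at most $\sqrt\epsilon\exp(H^{30})\leq1/H$.
\end{proof}

A small oscillation, in contrast, is passed on to the next level.

\begin{Proposition}\label{Pprop}
Eventually, the following holds. If level $n$ is slow, $v$ is reduced at level $n$, and $Q_n^{-1/10}\leq\delta_n\leq(H_n^+)^{-300}$, then $v$ is reduced at level $n+1$ and $\delta_{n+1}\geq Q_{n+1}^{-1/10}$.
\end{Proposition}

\begin{proof}
Put $N=H_n^+$, so that $X_{n-1}\ll\log X\ll N\ll Q\ll X$.

\emph{Step 1: reduction at level $n+1$.} Apply Lemma \ref{nf} with $N_n$. The resulting $\varphi$ satisfies $|\varphi-\rho|_0\leq2N^{-300}$. By the three lines theorem, $|\varphi-\rho|_{h/2}\leq2N^{-150}$. The remainder is at most $1/Q$. So Lemma \ref{nf} applies again, now with $N$. From here on $B$, $\varphi$ and $F$ denote the outcome of this second application.

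Solve $\psi(x+\eta)-\psi(x)=\varphi(x)-\rho$ with $\psi$ of zero mean. Then $\psi/X$ is tame, so $|\Im\psi|\leq1$ on the strip of width $X^{-2}$ in $\theta$. On this strip, $B'=R_{-\psi}B$ conjugates $S_{E-v}$ to $R_\rho(I+F')$ with $|F'|\leq C\exp(-N^{0.9})\leq N_{n+1}^{-100}$, by \eqref{slow}. Thus $v$ is reduced at level $n+1$ by $B'$.

By Lemma \ref{resp} at level $n+1$ with $H=Q^2$, it remains to bound the form $\cM_2$ of $B'$ from below. Put $\cN=B\mathbf nB^{-1}$, $\fc=\cN_{12}$ and
\[
\cL_\varphi=e(2\psi)\cL_0e(-2\psi)=e(-2\varphi)T-1 .
\]
By \eqref{G2}, $\|\cL_\varphi^{-1}f\|_0\leq X^C\|f\|_{C^{10}}$. The value $\cM_2(w,w')$ is the Fourier coefficient at $\pm(j,Q)$ of
\begin{equation}\label{three}
w'\bar\fc\,\cL_\varphi^{-1}(w\fc)+w\bar\fc\,\cL_\varphi^{-1}(w'\fc)-ww'\cN_{22}^2 .
\end{equation}
We call an error \emph{negligible} if it is $O(\exp(-N^c))$ for some constant $c>0$. A negligible error remains so after multiplication by a power of $X$. Truncating a tame function at degree $N$ makes an error that is negligible in $C^{10}$.

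\emph{Step 2: a transversal crossing.} By Lemma \ref{freq}(1), the points $m\omega$ with $0\leq m<Q$ are within $X^{-1/2}$ of distinct points of $Q^{-1}\Z/\Z$. The range of $2\varphi$ has length at least $Q^{-1/10}$, so it contains at least $\frac12Q^{9/10}$ of them modulo $1$. Call $m$ \emph{flat} if there is $x_m$ with
\[
\nT{2\varphi(x_m)-m\omega}\leq1/(10Q),\qquad|\varphi'(x_m)|\leq1/Q .
\]
Since $|\varphi''|\leq1$, Taylor's formula shows that the points $x_m$ of distinct flat $m$ are at distance at least $1/(2\sqrt Q)$. So there are at most $2\sqrt Q$ flat values. Fix $m$ that is not flat and satisfies $m\omega=2\varphi(x_0)$ modulo $1$ for some $x_0$.

\emph{Step 3: the crossing creates high harmonics.} The operator $\cL_\varphi$ commutes with translations in $y$. Hence $\cL_\varphi^{-1}e(my)=e(my)z(x)$, where $\|z\|_0\leq X^C$ and
\[
a(x)z(x+\eta)-z(x)=1,\qquad a=e(m\omega-2\varphi).
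\]
We claim that
\begin{equation}\label{window}
|\hat z(i)|\geq N^{-2}\quad\text{for some $i$ with }\big||i|-j\big|\leq N .
\end{equation}
Suppose not, and put $z_1=\cT_jz$. Then $aTz_1-z_1-1=(a\cT_j-\cT_ja)Tz$. The norm $\|\cdot\|_0$ of this function is at most
\[
\|a\|_0\sum_{||i|-j|\leq N}|\hat z(i)|+\|z\|_0\sum_{|s|>N}|\hat a(s)|\leq\tfrac12 .
\]
Put $A=|z_1|_0$ and $\tau=2\pi j\eta$. Bernstein's inequality gives $|z_1'|\leq2\pi jA$, and so $|Tz_1-z_1|\leq\tau A$. Evaluating at $x_0$, where $a=1$, we find $\tau A\geq\frac12$. Therefore, at every point,
\[
|a-1|\,|z_1|\leq\tfrac32+\tau A\leq4\tau A .
\]
On the interval of length $1/(2\pi j)$ centered at a maximum point of $|z_1|$ we have $|z_1|\geq A/2$. So on this interval $|a-1|\leq8\tau$, and hence $\nT{2\varphi-m\omega}\leq2\tau$. By the mean value theorem, $|\varphi'|\leq4\pi j\tau$ at some point of the interval. Since $j\tau\leq CX^{-7/9}$ and $Q\ll X$, this makes $m$ flat. The contradiction proves \eqref{window}.

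\emph{Step 4: the test functions.} Write the index in \eqref{window} as $i=\pm j-s$ with $|s|\leq N$, and use the same sign in $\pm(j,Q)$. By \eqref{nil}, $1/\fc$ is tame. Put $p=\cT_N(1/\fc)$ and
\[
w=e(my)\,p,\qquad w'=e\big(sx+(\pm Q-m)y\big)\,\bar p .
\]
These polynomials have degree at most $Q^2$ in $\theta$, and their norms $\|\cdot\|_0$ are at most $X_{n-1}^C$. Up to a negligible error, the first term of \eqref{three} is $e(sx\pm Qy)z(x)$, so it contributes $\hat z(i)$. The third term contributes a negligible amount, since $N\ll j$.

For the second term, put $f=w'\cT_N\fc$, which differs negligibly from $w'\fc$. Its modes are of the form $(l_1,\pm Q-m+l)$ with $|l_1|\leq3N$ and $|l|\leq2N$. Consider more generally all such modes with $|l_1|\leq N^3$. We have $\nT{m\omega-2\rho}\leq2N^{-90}$ and $\nT{Q\omega}\leq X^{-1/2}$. Hence
\[
l_1\eta+(\pm Q-m+l)\omega-2\rho=l\omega-4\rho+O(N^{-90})\pmod1 .
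\]
Now $l\omega=k\cdot\alpha$ for some $k$ with $|k|\leq NX_{n-1}$. So by \eqref{G2}, $\cL_0^{-1}$ has norm at most $N^4$ on these modes.

Write $\cL_\varphi=\cL_0+VT$, where $V=e(-2\varphi)-e(-2\rho)$ depends only on $x$ and $\|V\|_0\leq N^{-80}$. Put $V_1=\cT_NV$ and
\[
g=\sum_{0\leq t\leq N}\cL_0^{-1}(-V_1T\cL_0^{-1})^tf .
\]
All modes in this sum lie in the range just considered, and each factor $V_1T\cL_0^{-1}$ has norm at most $N^{-70}$ there. Therefore $\cL_\varphi g-f$ is negligible in $C^{10}$, and $\cL_\varphi^{-1}(w'\fc)-g$ is negligible. The modes of $g$ have $|l_1|\leq N^3\ll j$. So the second term of \eqref{three} also contributes a negligible amount.

We conclude that $|\cM_2(w,w')|\geq\frac12N^{-2}$. Thus the norm of $\cM_2$ is at least $N^{-3}\geq1/N_{n+1}$, and Lemma \ref{resp} applies.
\end{proof}

\subsection{Proof of Theorem \ref{pos}}

Fix $\gamma>0$. Since $\sum\nu(\mathcal B_n)<\infty$, almost every $(E,\lambda,\xi)$ belongs to only finitely many $\mathcal B_n$. Outside $\mathcal B_n$ we have
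\begin{equation}\label{alt}
\delta_n\geq1/H_n^-\qquad\text{or}\qquad\delta_n\leq(H_n^+)^{-300}.
\end{equation}
Suppose that $v=\lambda v_\xi$ is good, and that \eqref{alt} and the conclusions of Propositions \ref{Pper}--\ref{Pprop} hold for all large $n$. Take a large periodic level $n_0$, and let $n_1$ be the next periodic level. We claim that for $n_0<n\leq n_1$ the potential $v$ is reduced at level $n$ and $\delta_n\geq Q_n^{-1/10}$.

For $n=n_0+1$ this follows from Propositions \ref{Pper} and \ref{Pstart}. Suppose it holds at a slow level $n$. Proposition \ref{Pkill} rules out the first case of \eqref{alt}, and Proposition \ref{Pprop} then gives the claim at level $n+1$. At $n=n_1$ the claim contradicts the bound $\delta_{n_1}\leq1/Q_{n_1}$ of Proposition \ref{Pper}. By Fubini's theorem, the Borel set of $(E,\lambda,\xi)$ for which $\lambda v_\xi$ is good therefore has measure zero, for every $\gamma>0$.

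On the other hand, fix $(\lambda,\xi)$. We show that for almost every $E\in Z$ the potential is good for some rational $\gamma>0$. By Proposition \ref{kotani}, the integrals in \eqref{G1} are at most $\int\|B\|^2<\infty$. The values of $\rho$ that violate \eqref{G2} for every $\gamma$ form a null set. Its preimage in $Z$ is null, because $\rho$ is monotone and $\rho'\neq0$ almost everywhere on $Z$. Hence the set of $(E,\lambda,\xi)$ with $L(\alpha,E-\lambda v_\xi)=0$ has measure zero. \qed

\end{document}
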